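\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{remark}
\newtheorem{defn}{Definition}
\newtheorem{example}{Example}
\newcommand{\BZ}{\mathbf{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\mult}{mult}

\title{Tangencies and intersections of algebraic varieties\\ in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that two families of $n$ algebraic varieties of dimension $e$ and bounded complexity determine $O(n^{2-1/(e+1)})$ isolated intersection points, unless they have subfamilies of size $\lceil n^{1/(e+1)}\rceil$ in which at least half of the pairs meet. This extends the two-rich point bound of Guth and Katz from lines to varieties of every dimension. It holds in characteristic zero, and in characteristic $p$ when $n\le cp^{1+1/e}$. As a consequence, the bound on hypersurface tangencies conjectured by Ellenberg, Solymosi and Zahl, which is false as stated, holds in this range once the same obstruction is excluded. We also prove their conjecture on higher-order tangencies of plane curves, without its restriction on the number of curves.

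For the first result, we place many of the intersection points on a complete intersection and compare Hilbert functions. If there are too many points, then the two families cut some variety in pieces of complementary dimension. These pieces may have large degree. The key step is to show that they nevertheless move in a bounded number of algebraic families.
\end{abstract}

\section{Introduction}
We study how often $n$ algebraic varieties can meet or touch. Ellenberg, Solymosi and Zahl \cite{ESZ} proved that $n$ plane curves of bounded degree have $O(n^{3/2})$ points of tangency. They closed with two conjectures, one on hypersurfaces and one on tangencies of higher order. We address both. The question about hypersurfaces leads to a general theorem on intersecting varieties, which is our main result.

Throughout, $k$ is an algebraically closed field of characteristic $p$. Conditions such as $p>C$ or $n\le cp^{\gamma}$ are void when $p=0$. The results apply over any field, provided that the hypotheses are read over its algebraic closure.

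\subsection{Intersecting varieties}
Two families of $n$ lines in three-space can meet in $n^2$ points if they lie in a plane or a quadric. Guth and Katz \cite{GK} showed that there are $O(n^{3/2})$ intersection points when no such surface contains more than $n^{1/2}$ of the lines. In higher dimensions there are many more degenerate configurations. We will not try to list them. Our only hypothesis concerns which pairs of varieties meet.

\begin{defn}[Two-rich points]
A \emph{variety of complexity at most $D$} is a set $\BZ(f_1,\dots,f_D)\setminus\BZ(g)\subset k^m$, where $m\le D$ and the polynomials have degree at most $D$. Let $\cA,\cB$ be finite families of varieties in $k^m$, with repetitions allowed. A point is \emph{two-rich} if it is an isolated point of $A\cap B$ for some $A\in\cA$ and $B\in\cB$.
\end{defn}

\begin{defn}[Sparse pairs of families]
The pair $(\cA,\cB)$ is \emph{$s$-sparse} if, whenever we choose $s$ members of $\cA$ and $s$ members of $\cB$, fewer than half of the resulting $s^2$ pairs intersect.
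\end{defn}

\begin{thm}\label{main}
For all $D,e\ge1$ there are $c,C>0$ with the following property. Let $\cA$ and $\cB$ each consist of at most $n$ varieties of dimension at most $e$ and complexity at most $D$, where $n\le cp^{1+1/e}$. If $(\cA,\cB)$ is $s$-sparse, then the number of two-rich points is at most
\[
C\Big(n^{2-\frac1{e+1}}+s\,n^{2-\frac2{e+1}}\Big).
\]
\end{thm}

The first term dominates for $s\le n^{1/(e+1)}$. The exponents depend neither on the ambient dimension nor on the number of parameters needed to describe a variety. For $e=1$ the bound takes the familiar form $n^{3/2}+sn$.

\begin{cor}\label{zar}
Consider $n\le cp^{1+1/e}$ varieties of dimension at most $e$ and complexity at most $D$. If their intersection graph contains no $K_{s,s}$, then it has $O_{D,e,s}(n^{2-1/(e+1)})$ edges.
\end{cor}

\subsection{Tangent hypersurfaces}
Let $\mathcal S$ be a set of irreducible hypersurfaces in $k^d$. For a point $x$ and a hyperplane $H\ni x$, let $\mult(x,H)$ count the members of $\mathcal S$ that are smooth at $x$ with tangent hyperplane $H$. Any two of these are \emph{tangent} at $x$. Let $\cT(\mathcal S)$ be the set of pairs $(x,H)$ with $\mult(x,H)\ge2$. Conjecture 2 of \cite{ESZ} predicts that for $n$ hypersurfaces of bounded degree, these multiplicities sum to $O(n^{2-1/d})$. This fails for $d\ge3$, even if no two hypersurfaces are tangent along a curve.

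\begin{example}
Let $p\ne2$ and $d\ge3$. Take $n/2$ hypersurfaces of each of the forms
\[
x_d=(x_1-a)^2+x_3^2+\dots+x_{d-1}^2,\qquad x_d=(x_2-b)^2 .
\]
Two of the same form are nowhere tangent. Two of different forms are tangent exactly at $(a,b,0,\dots,0)$. Thus $|\cT(\mathcal S)|=n^2/4$. A similar configuration of spheres appears in \cite{ZahlSpheres}.
\end{example}

Dense subfamilies of this kind are the only obstruction to the conjectured bound.

\begin{thm}\label{hyper}
For all $D\ge1$ and $d\ge3$ there are $c,C>0$ with the following property. Let $\mathcal S$ be a set of $n\le cp^{d/(d-1)}$ irreducible hypersurfaces in $k^d$ of degree at most $D$, any two of which are tangent at finitely many points. Suppose that between any two disjoint $s$-element subsets of $\mathcal S$, fewer than half of the pairs are tangent. Then
\[
\sum_{(x,H)\in\cT(\mathcal S)}\mult(x,H)\le C\big(n^{2-1/d}+s\,n^{2-2/d}\big).
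\]
In particular, the sum is $O(n^{2-1/d})$ if $s\le n^{1/d}$.
\end{thm}

For spheres, Theorem \ref{main} gives a smaller exponent.

\begin{cor}\label{spheres}
Let $d\ge3$ be odd. If the tangency graph of $n$ spheres in $\mathbb R^d$ contains no $K_{s,s}$, then it has $O_{d,s}(n^{2-2/(d+1)})$ edges.
\end{cor}

\subsection{Higher-order tangency}
Two plane curves that are smooth at $x$ have the same \emph{$r$-jet} at $x$ if their intersection multiplicity there is at least $r+1$. Ordinary tangency is the case $r=1$. For a set $\mathcal L$ of curves, let $\mult(J)$ count the curves with the $r$-jet $J$, and let $\cT_r(\mathcal L)$ be the set of $r$-jets with $\mult(J)\ge2$.

\begin{thm}\label{jets}
Let $r\ge1$ and $p>D^2$. Every set $\mathcal L$ of $n$ irreducible curves in $k^2$ of degree at most $D$ satisfies
\[
\sum_{J\in\cT_r(\mathcal L)}\mult(J)\le C_D\,n^{(r+2)/(r+1)}.
\]
\end{thm}

This was conjectured for $n\le cp^{r+1}$ in \cite[Conjecture 1]{ESZ}; see also \cite[Conjecture 14]{ZahlJets}. Theorem \ref{jets} has no restriction on $n$, so for $r=1$ it removes the hypothesis $n\le cp^2$ from the main theorem of \cite{ESZ}. The bound is attained over $\mathbb F_q$. There are $2q^{r+1}$ graphs of polynomials of degree at most $r+1$ whose $x^{r+1}$ coefficient is $0$ or $1$, and each of the $q^{r+2}$ non-vertical $r$-jets lies on two of them.

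\subsection{Previous work}
Zahl \cite{ZahlJets} proved the real case of Theorem \ref{jets}. Our proof follows the argument of \cite{ESZ}, with the addition of commutators. For graphs of polynomials, a related argument with derivatives of an interpolating polynomial is due to Kalev and Ta-Shma \cite{KT}.

For spheres in three dimensions, Zahl \cite{ZahlSpheres} obtained the exponent $3/2$ from Lie's line--sphere correspondence. Crowley and Vitturi \cite{CV} obtained the exponent $2-1/d+\eps$ for spheres in $\mathbb R^d$, assuming that few tangency points lie on any low-degree subvariety of a sphere. Under the hypothesis of Corollary \ref{spheres}, the semi-algebraic Zarankiewicz theorem \cite{FPSSZ} gives the exponent $2-2/(d+2)+\eps$. Milojevi\'c, Sudakov and Tomon \cite{MST} proved a bound with the exponent of Corollary \ref{zar} for incidences between points and $e$-dimensional varieties.

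The two-rich bound of \cite{GK} was extended to other fields by Koll\'ar \cite{Kollar}, and to curves of bounded degree by Guth and Zahl \cite{GZ}. Walsh \cite{W20,W23} treated curves in any dimension, and more generally varieties meeting in codimension one.

The closest work to Theorem \ref{main} is that of Tidor, Yu and Zakharov \cite{TYZ} on distinct distances in $\mathbb R^3$; for that problem in higher dimensions, see \cite{OAI}. They state a bound of $O(n^{5/3}\log^2n)$ for two-rich points of planes in $\mathbb R^5$, and announce analogues in all dimensions. Their hypotheses limit the total degree in which the planes cut any other variety, of arbitrarily large degree, and they explain why this can be hard to verify. Theorem \ref{main} has a combinatorial hypothesis and no logarithmic loss. From Walsh and from \cite{TYZ} we take the strategy of working on an approximate complete intersection. Lower bounds for Hilbert functions of the kind in Section \ref{ci} go back to Chardin and Philippon \cite{CP}. Lemma \ref{rulings} takes the place of the Cayley--Salmon theorem, of which \cite{GZ,TYZ} prove versions for curves and flats.

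\subsection{Proof sketch}
We outline the proof of Theorem \ref{main}. Suppose that each variety carries $N$ two-rich points. Choose polynomials $F_1,F_2,\dots$ through these points, with degrees $u_1\le u_2\le\cdots$ as small as possible, so that $Z_i=\BZ(F_1,\dots,F_i)$ has dimension $m-i$. Put $u_0=1$. Say that typical members of $\cA$ and $\cB$ cut $Z_i$ in dimensions $a_i$ and $b_i$. The intersections we count are isolated, so $a_i+b_i\le m-i$.

For degrees $u$ between $u_i$ and $u_{i+1}$, the Hilbert function of the points grows like $u^{m-i}$. For the points on a single $B$, the exponent is at most $b_i$. The ratio of the two functions never exceeds $n$. If $a_i+b_i<m-i$ at every stage, this and B\'ezout's theorem give
\[
\prod_i(u_{i+1}/u_i)^{a_i+1}\lesssim n,\qquad N\lesssim\prod_i(u_{i+1}/u_i)^{a_i}.
\]
Since $a_i\le e$, we obtain $N\lesssim n^{e/(e+1)}$.

Otherwise the pieces $A\cap Z_i$ and $B\cap Z_i$ have complementary dimensions for some $i$. We show that on each component of $Z_i$ they move in boundedly many families. An isolated intersection of complementary dimensions survives deformation, so most pairs from two of these families meet. This contradicts sparseness.

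There are two difficulties. The pieces have unbounded degree, so there is no flecnode polynomial to detect them. This is handled in Section \ref{ruled}. Also, different points may call for different degrees $u_i$, and pigeonholing would cost logarithms. We avoid that loss with an extremal choice of points, described in Sections \ref{ci} and \ref{mainproof}. Sections \ref{apps} and \ref{jetproof} prove the remaining results.

\section{Algebraic geometry preliminaries}
The degree of a closed set is the sum of the degrees of its irreducible components. We write $\dim_x$ for local dimension at $x$, and $X\lesssim Y$ for $X=O(Y)$. Given polynomials $F_1,\dots,F_l$, we put $Z_i=\BZ(F_1,\dots,F_i)$ and $Z_0=k^m$. If $x\in Z_l$ and the differentials $dF_i(x)$ are independent, then each $Z_i$ is smooth of dimension $m-i$ at $x$. In particular, only one component of $Z_i$ contains $x$.

\subsection{B\'ezout's theorem}
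We use the fact that an isolated common zero of $m$ polynomials on $k^m$ has multiplicity at most the product of their degrees \cite[Section 12.3]{Fulton}. We also need the following variant.

\begin{lem}\label{bezout}
Let $W\subset k^m$ be closed and irreducible, and let $\deg F_i\le u_i$ with $1\le u_1\le\dots\le u_l$. Let $S\subset W\cap Z_l$ be a set with $\dim_x(W\cap Z_i)=a_i$ for all $x\in S$ and $0\le i\le l$. Then the $a_l$-dimensional components of $W\cap Z_l$ that meet $S$ have total degree at most $\deg W\prod_{i=1}^lu_i^{a_{i-1}-a_i}$.
\end{lem}
\begin{proof}
Each difference $a_{i-1}-a_i$ is $0$ or $1$. Starting from $W$, suppose the components in question are covered by irreducible $a_{i-1}$-dimensional subvarieties of $W$, each meeting $S$. If $a_i<a_{i-1}$, then none of these lies in $Z_i$. Cut each by one of $F_1,\dots,F_i$ that does not vanish on it, and discard the components that miss $S$. The total degree grows by a factor of at most $u_i$.
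\end{proof}

\subsection{Hilbert functions}
For $Y\subset k^m$ and real $u\ge1$, let $h_Y(u)$ be the dimension of the space of restrictions to $Y$ of polynomials of degree at most $u$. If $Y$ is closed of pure dimension $r$, then
\begin{equation}\label{upper}
h_Y(u)\le(r+1)u^r\deg Y.
\end{equation}
Indeed, the Veronese image of an irreducible $Y$ has degree at most $u^r\deg Y$, so it spans a projective space of dimension less than $u^r\deg Y+r$. Now sum over components. Our lower bounds all come from the next lemma.

\begin{lem}\label{growth}
Let $S_1\subset S$ be finite sets, $u\ge1$, and $\lambda$ a positive integer. For each $x\in S_1$, let $Y_x$ be a variety that is smooth of dimension $r$ at $x$. Suppose that every polynomial of degree at most $2\lambda u$ vanishing on $S$ has order at least $\lambda$ at $x$ along $Y_x$, for all $x\in S_1$. Then $h_S(2\lambda u)\ge\lambda^rh_{S_1}(u)/r!$.
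\end{lem}
\begin{proof}
Choose $\Gamma\subset S_1$ of size $h_{S_1}(u)$ and polynomials $g_x$ of degree at most $u$ with $g_x(y)=\delta_{xy}$ for $x,y\in\Gamma$. The polynomials $g_x^\lambda q$ with $\deg q<\lambda$ span $\bigoplus_{x\in\Gamma}\mathcal O_{Y_x,x}/\mathfrak m_x^\lambda$. So the polynomials of degree at most $2\lambda u$ map onto this space, and those vanishing on $S$ map to zero. Each summand has dimension $\binom{\lambda+r-1}{r}\ge\lambda^r/r!$.
\end{proof}

\subsection{Radicals in families}
A polynomial in $(x,\xi)\in k^m\times k^M$ has \emph{type} $(u,D)$ if its degree is at most $u$ in $x$ and at most $D$ in $\xi$.

\begin{lem}\label{radical}
For all $D,M$ there is $C$ such that the following holds when $p>C$. Let $Z\subset k^m$ be closed and irreducible, and let $G$ be a list of at most $D$ polynomials of type $(u,D)$. Then there is a polynomial $R(x)$ of degree at most $Cu$, not vanishing identically on $Z$, and a list $G'$ of at most $C$ polynomials of type $(Cu,C)$, with the following property. Over $Z\setminus\BZ(R)$, the scheme defined by $G'$ is flat, has reduced fibers, and has the same points as $\BZ(G)$.
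\end{lem}
\begin{proof}
Consider the affine space over $\mathbb Q$ of all $D$-tuples of polynomials in $\xi$ of degree at most $D$. At the generic point of an irreducible subvariety, choose generators for the radical of the corresponding ideal and clear denominators. Over a dense open subset they define a flat family with geometrically reduced fibers and the correct points \cite[6.9.1 and 9.7.7]{EGA}. Noetherian induction gives a finite stratification with such generators on each stratum. It remains valid modulo all but finitely many primes.

Substitute the coefficients of $G(x,\cdot)$, which have degree at most $u$ in $x$. The generic point of $Z$ maps to one stratum. Its generators give $G'$, and an inequation defining it gives $R$.
\end{proof}

If $Z\setminus\BZ(R)$ is smooth, then this scheme is reduced, and each of its irreducible components dominates $Z$. There are $O_{D,M}(1)$ components, by B\'ezout's theorem on the generic fiber.

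\section{Point sets and complete intersections}\label{ci}
Let $S\subset k^m$ be finite and nonempty. For $0\le l\le m$, let $\Delta_l(S)$ be the least degree of a closed set of pure codimension $l$ containing $S$. Fix a real number $U\ge1$, the \emph{cutoff}, and put
\[
E(u)=\min_{0\le l\le m}\Delta_l(S)\,u^{m-l}\qquad(1\le u\le U).
\]
Then $E(1)=1$, and $\log E$ is a concave function of $\log u$ with slopes in $\{0,\dots,m\}$. Hence
\[
E(u)=\prod_{i=1}^m\min(u,u_i)
\]
for some $1\le u_1\le\dots\le u_m\le U$. We call these numbers the \emph{profile} of $S$. Let $L$ be the number of them that are less than $U$. Put $u_0=1$ and $u_{m+1}=U$, so that $u_{L+1}=U$. Evaluating $E$ at $u_l$ gives
\begin{equation}\label{delta}
\Delta_l(S)\ge u_1\cdots u_l .
\end{equation}
If $l\le L$, then the slope to the right of $u_l$ is at most $m-l$, so some index $i\ge l$ attains the minimum defining $E(u_l)$. By \eqref{upper},
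\begin{equation}\label{slope}
h_S(\lambda u_l)\le(m+1)\lambda^{m-l}E(u_l)\qquad(\lambda\ge1).
\end{equation}

\begin{defn}[Stable set]
The \emph{density} of $S'\subset S$ is $|S'|/|S|$. The set $S$ is \emph{$\eps$-stable} if every subset $S'$ of density $\theta>0$ satisfies $\Delta_l(S')\ge\theta^{1/\eps}u_1\cdots u_l$ for $1\le l\le m$.
\end{defn}

\begin{lem}\label{structure}
For all $m$ and $\eps,\theta>0$ there is $C$ such that the following holds when $p>C$. Let $S$ be $\eps$-stable, and let $S'\subset S$ have density at least $\theta$. Then $h_{S'}(U)\ge E(U)/C$. Moreover, there are polynomials $F_1,\dots,F_L$ with $\deg F_i\le Cu_i$ that vanish, with independent differentials, at each of at least $|S|/C$ points of $S'$.
\end{lem}
\begin{proof}
We prove two statements by induction on $l$. Each is asserted for all $\theta>0$ and all $S'$ of density at least $\theta$. The constants and the lower bound on $p$ may depend on $\theta$.
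\begin{itemize}
\item[$(H_l)$] $h_{S'}(u_l)\gtrsim E(u_l)$.
\item[$(P_l)$] There are $F_1,\dots,F_l$ with $\deg F_i\lesssim u_i$ that vanish, with independent differentials, on a subset of $S'$ of density $\gtrsim1$.
\end{itemize}
Both are trivial for $l=0$. The lemma consists of $(H_{L+1})$ and $(P_L)$.

\emph{$(H_l)$ and $(P_l)$ imply $(H_{l+1})$.} This is trivial for $l=m$, so let $l<m$. Replace $S'$ by the subset from $(P_l)$, and let $Y_x$ be the component of $Z_l$ through $x\in S'$. These components have total degree $\lesssim u_1\cdots u_l$. Put $v=\kappa u_{l+1}$ for a small constant $\kappa$. If $v<2u_l$, then $(H_l)$ already gives the claim.

Otherwise, let $G$ be a generic polynomial of degree at most $v$ vanishing on $S'$, possibly zero. The points $x$ with $G|_{Y_x}\ne0$ lie in a closed set of pure codimension $l+1$ and degree $\lesssim\kappa u_1\cdots u_{l+1}$. By stability, they form less than half of $S'$ if $\kappa$ is small. At the other points, every polynomial of degree at most $v$ vanishing on $S'$ vanishes on $Y_x$. Apply Lemma \ref{growth} to these points with $\lambda=\lfloor v/(2u_l)\rfloor$. Together with $(H_l)$, it gives
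\[
h_{S'}(u_{l+1})\gtrsim(u_{l+1}/u_l)^{m-l}E(u_l)=E(u_{l+1}).
\]

\emph{$(H_l)$ and $(P_{l-1})$ imply $(P_l)$ for $1\le l\le L$.} Replace $S'$ by the subset from $(P_{l-1})$. We may assume that one maximal minor of the Jacobian of $F_1,\dots,F_{l-1}$ is nonzero throughout $S'$. Cramer's rule gives $m-l+1$ polynomial vector fields of degree $O(u_l)$ that annihilate these polynomials and span the tangent space of $Z_{l-1}$ at each point of $S'$.

Let $\lambda$ be a large constant, and let $G$ be a generic polynomial of degree at most $2\lambda u_l$ vanishing on $S'$. Suppose that $G$ has order at least $\lambda$ along $Z_{l-1}$ at half of the points of $S'$. Lemma \ref{growth} and $(H_l)$ then give $h_{S'}(2\lambda u_l)\gtrsim\lambda^{m-l+1}E(u_l)$, with a constant independent of $\lambda$. For large $\lambda$ this contradicts \eqref{slope}.

So on a subset of density $\gtrsim1$, the order is a fixed integer $r$ with $1\le r<\lambda$. If $p>\lambda$, then at each such point some $(r-1)$-fold derivative of $G$ by our vector fields has order exactly one along $Z_{l-1}$. There are $O(1)$ such derivatives, each of degree $O(u_l)$. Let $F_l$ be the one that works most often.
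\end{proof}

\section{Doubly ruled varieties}\label{ruled}
In this section $\deg F_i\le u_i$ for $1\le i\le l$, where $1=u_0\le u_1\le\dots\le u_l=u$. We fix an irreducible component $Z$ of $Z_l$ on which $dF_1,\dots,dF_l$ are generically independent. For integers $a_0\ge\dots\ge a_l\ge0$, put
\begin{equation}\label{defP}
P_a=\prod_{i=0}^{l-1}(u_{i+1}/u_i)^{a_i}=u^{a_l}\prod_{i=1}^lu_i^{a_{i-1}-a_i}.
\end{equation}
A variety of complexity at most $D$ is specified by a vector of coefficients $\xi\in k^M$, with $M=O_D(1)$. We write it as $V_\xi=\BZ(f_\xi)\setminus\BZ(g_\xi)$, where $f_\xi$ is a tuple of polynomials. Let $\pi(x,\xi)=\xi$.

\subsection{Pieces that move}
The next lemma says that the pieces $V_\xi\cap Z$ fall into boundedly many algebraic families, apart from those inside one hypersurface of degree $O(u)$.

\begin{lem}\label{rulings}
Let $X\subset k^M$ be closed. There is $C=C(D,\deg X)$ such that the following holds when $p>CP_a$. There is a polynomial $R$ of degree at most $Cu$ for which $Z^\circ=Z\setminus\BZ(R)$ is nonempty and smooth. There are also at most $C$ irreducible closed sets $W\subset Z^\circ\times X$ such that:
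\begin{itemize}
\item[(a)] $f_\xi(x)=0$ on each $W$, and $\dim W\ge\dim\overline{\pi(W)}+a_l$;
\item[(b)] these sets cover all $(x,\xi)\in Z^\circ\times X$ with $x\in V_\xi$ and $\dim_x(V_\xi\cap Z_i)=a_i$ for $0\le i\le l$.
\end{itemize}
\end{lem}
\begin{proof}
Write $a=a_l$ and $F=(F_1,\dots,F_l)$. Begin by removing from $Z$ the zeros of a maximal Jacobian minor of $F$ that is not identically zero on $Z$. Let $\Sigma_0\subset Z^\circ\times X$ be the set where $f_\xi(x)=0$.

Given $\Sigma_j$, use Lemma \ref{radical} to shrink $Z^\circ$ and find equations $G_j$ that define $\Sigma_j$ as a reduced scheme, flat over $Z^\circ$. Then put
\[
\Sigma_{j+1}=\{(x,\xi)\in\Sigma_j:\ \dim\ker\partial_x(F,G_j)(x,\xi)\ge a\}.
\]
This kernel is the kernel of $d\pi$ on the tangent space of $\Sigma_j$. The condition is given by minors of type $(O(u),O(1))$, so the process can be repeated. Continue until $G_{M+1}$ has been found. Let $R$ be the product of the polynomials removed, and restrict everything to the final $Z^\circ$.

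If $(x,\xi)$ is as in (b), then $x$ lies on an irreducible $a$-dimensional subvariety $Y$ of $V_\xi\cap Z^\circ$. All tangent spaces of $Y$ have dimension at least $a$. By induction, $Y\times\{\xi\}\subset\Sigma_j$ for every $j$. We take the sets $W$ to be the components of $\Sigma_{M+1}$ that contain such a pair. It remains to prove the inequality in (a).

Choose components $W_j$ of $\Sigma_j$ with $W=W_{M+1}\subset\dots\subset W_0$. All of them dominate $Z$, so their dimensions take at most $M+1$ values. Hence $W_j=W_{j+1}$ for some $j$. Near a general point of $W_j$, the set $\Sigma_j$ coincides with $W_j$, and $\ker d\pi$ has dimension at least $a$. This is a property of $W_j$ alone, so $W_j$ survives all later steps. Therefore $W=W_j$.

Suppose that $a'=\dim W-\dim\overline{\pi(W)}$ is less than $a$. Adjoin $a'$ coordinates of $x$ to $\pi$, to obtain a dominant and generically finite map
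\[
\pi'\colon W\to\overline{\pi(W)}\times k^{a'}.
\]
Its differential has a nonzero kernel at a general point, so $\pi'$ is inseparable. This is impossible if $p=0$. If $p>0$, then the fiber of $\pi'$ through a general point $(y,\xi)\in W$ has length at least $p$ at that point.

We bound this length by B\'ezout's theorem. The ideal $J\subset\mathcal O_{k^m,y}$ of the fiber is generated by $F$, $G_j(\cdot,\xi)$ and $a'$ linear polynomials, all of degree $O(u)$. It contains $f_\xi$, since $W$ is reduced. As $W$ contains a pair from (b), upper semicontinuity gives
\[
\dim_y(\BZ(f_\xi)\cap Z_i)\le a_i\qquad(0\le i\le l).
\]
Take $m-a_0$ generic linear combinations of $f_\xi$. For each $i\ge1$, take $a_{i-1}-a_i$ generic combinations of $f_\xi,F_1,\dots,F_i$. Finally, take $a$ generic combinations of the generators of $J$. Each choice lowers the local dimension at $y$ by one. We obtain $m$ polynomials in $J$ with an isolated zero at $y$, and the product of their degrees is $O(P_a)$. Hence $p=O(P_a)$, contrary to assumption.
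\end{proof}

\subsection{From two rulings to a dense subfamily}
\begin{prop}\label{dense}
There is $C_0=C_0(D)$ with the following property. Let $\cA,\cB$ be families of varieties of complexity at most $D$, and let $S\subset Z$ be finite and nonempty. Suppose that each $x\in S$ is an isolated point of $A_x\cap B_x$, where $A_x\in\cA$ and $B_x\in\cB$, and that
\[
\dim_x(A_x\cap Z_i)=a_i,\qquad\dim_x(B_x\cap Z_i)=b_i\qquad(0\le i\le l).
\]
Assume also that:
\begin{itemize}
\item[(i)] $a_l+b_l=\dim Z$;
\item[(ii)] every polynomial of degree at most $C_0u$ that does not vanish identically on $Z$ has at most $|S|/C_0$ zeros in $S$;
\item[(iii)] $|S|\ge C_0s(|\cA|+|\cB|)$;
\item[(iv)] $p>C_0\max(P_a,P_b)$.
\end{itemize}
Then $(\cA,\cB)$ is not $s$-sparse.
\end{prop}
\begin{proof}
Let $\xi_x,\eta_x$ be the coefficient vectors of $A_x,B_x$. Implied constants in this proof do not depend on $C_0$. Suppose we have $S_0\subset S$ with $|S_0|\gtrsim|S|$, and irreducible closed sets $X,Y\subset k^M$ of degree $O(1)$, such that $\xi_x\in X$ and $\eta_x\in Y$ for all $x\in S_0$. Initially $S_0=S$ and $X=Y=k^M$. We will either finish the proof or find new such data with smaller $\dim X+\dim Y$. The second outcome can occur at most $2M$ times, so one large $C_0$ serves for all rounds.

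Apply Lemma \ref{rulings} to $X$ and to $Y$, and let $Z^\circ$ be the intersection of the two open sets. By (ii) and pigeonholing, there are sets $W,W'$ from the lemma and $S_1\subset S_0\cap Z^\circ$ such that $|S_1|\gtrsim|S|$, and $(x,\xi_x)\in W$ and $(x,\eta_x)\in W'$ for all $x\in S_1$. Put $X_1=\overline{\pi(W)}$ and $Y_1=\overline{\pi(W')}$.

Fix $x\in S_1$, and let $\Omega$ be a component of $W\times_{Z^\circ}W'$ through $(x,\xi_x,\eta_x)$. Since $Z^\circ$ is smooth, its diagonal is locally defined by $\dim Z$ equations. Thus by (i),
\[
\dim\Omega\ge\dim W+\dim W'-\dim Z\ge\dim X_1+\dim Y_1.
\]
The point $(x,\xi_x,\eta_x)$ is isolated in its fiber over $X_1\times Y_1$, so $\Omega$ dominates $X_1\times Y_1$. The product $g_\xi g_\eta$ is nonzero at this point, and hence on a dense open subset of $\Omega$. Therefore $V_\xi\cap V_\eta\ne\emptyset$ for a general $(\xi,\eta)\in X_1\times Y_1$.

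By quantifier elimination, the set of all $(\xi,\eta)$ with $V_\xi\cap V_\eta\ne\emptyset$ is a union of $O(1)$ varieties of complexity $O(1)$. One of them contains a dense subset of $X_1\times Y_1$. Its inequation is a polynomial $Q$ of degree $O(1)$, not identically zero on $X_1\times Y_1$, such that
\[
Q(\xi_x,\eta_y)\ne0\quad\Longrightarrow\quad A_x\cap B_y\ne\emptyset\qquad(x,y\in S_1).
\]

Choose $x,y\in S_1$ uniformly and independently. Suppose first that $Q(\xi_x,\eta_y)\ne0$ with probability at least $1/2$. Each intersection $A\cap B$ has $O(1)$ isolated points. So by (iii), no value of $A_x$ or of $B_y$ has probability greater than $1/s$. Any distribution with this property is a convex combination of uniform distributions on $s$-element sets. By averaging, there are $s$ members of $\cA$ and $s$ members of $\cB$ for which at least half of the pairs meet.

Suppose instead that $Q(\xi_x,\eta_y)=0$ with probability greater than $1/2$. There are two cases.
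\begin{itemize}
\item For at least a quarter of the points $y$, the polynomial $Q(\cdot,\eta_y)$ vanishes on $X$. Choose $\xi\in X$ with $Q(\xi,\cdot)|_Y\ne0$. This polynomial vanishes at all the corresponding $\eta_y$.
\item Otherwise, for some $y$ the polynomial $Q(\cdot,\eta_y)$ is nonzero on $X$ and vanishes at $\xi_x$ for at least a quarter of the points $x$.
\end{itemize}
Cut $Y$ or $X$ by the polynomial found, and keep the component that accounts for the most points. This gives the new data.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{mainproof}
Each variety has $O(1)$ irreducible components, all of complexity $O(1)$. Number the components of each variety and pigeonhole on the numbers. This preserves sparseness, so we may assume that all the varieties are irreducible.

Suppose the theorem fails. Then there is a sequence of counterexamples, with $D,e,m$ fixed, in which $C\to\infty$ and $c\to0$. Asymptotic notation refers to this sequence, and we pass to subsequences freely. Write $4nN$ for the number of two-rich points. Choose $t$ so that $t/n^{1/(e+1)}$ tends to infinity sufficiently slowly. Then
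\begin{equation}\label{params}
n=o(t^{e+1}),\qquad t^e+st^{e-1}=o(N).
\end{equation}
Also, either $p=0$ or $n^{e/(e+1)}=o(p)$.

Assign each two-rich point $x$ to one pair $(A_x,B_x)$ in whose intersection it is isolated. Repeatedly delete any variety with fewer than $N$ assigned points, together with those points. At most $2nN$ points are lost. Let $\cT$ be the set of remaining points. Every remaining variety has at least $N$ assigned points in $\cT$.

\subsection{An extremal set of points}
Let $S\subset\cT$ be nonempty. Consider the polynomials that vanish on $S$ but do not vanish identically on any $e$-dimensional variety among the $A_x,B_x$ with $x\in S$. Let $\sigma(S)$ be the least $\sigma\ge1$ for which one of them has degree at most $\sigma$, or $t$ if that is smaller. Define
\[
U(S)=t\Big(\frac t{\sigma(S)}\Big)^e,\qquad
\phi_l(S)=\max_{0\le i\le l}\frac{U(S)^i}{\Delta_i(S)},\qquad
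\Phi(S)=|S|\Big(U(S)\prod_{l=1}^m\phi_l(S)\Big)^{\eps},
\]
where $\eps=1/(2e(e+1)(m^2+1))$. Fix a set $S$ that maximizes $\Phi$. Write $\sigma=\sigma(S)$ and $U=U(S)\ge t$. Let $u_1,\dots,u_m$ be the profile of $S$ with cutoff $U$, and let $L$ be as in Section \ref{ci}. By \eqref{delta},
\begin{equation}\label{phi}
\phi_l(S)\le\prod_{i=1}^l(U/u_i).
\end{equation}

None of $U,\phi_1,\dots,\phi_m$ decreases when we pass to a subset $S'$. If $S'$ has density $\theta$, then by maximality each grows by a factor of at most $\theta^{-1/\eps}$. Since $\phi_l(S')\ge U^l/\Delta_l(S')$, it follows from \eqref{phi} that $S$ is $\eps$-stable. It also follows that $\sigma(S')\gtrsim\sigma$ whenever $\theta\gtrsim1$.

Lemma \ref{structure} gives a subset $S'$ of density $\gtrsim1$ and polynomials $F_1,\dots,F_L$, with $\deg F_i\lesssim u_i$, that vanish on $S'$ with independent differentials. After pigeonholing, the numbers
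\[
a_i=\dim_x(A_x\cap Z_i),\qquad b_i=\dim_x(B_x\cap Z_i)\qquad(0\le i\le L)
\]
do not depend on $x\in S'$. We may assume that they and $L$ are constant along the sequence. Since $Z_i$ is smooth at $x$ and $x$ is isolated in $A_x\cap B_x$,
\begin{equation}\label{proper}
a_i+b_i\le m-i.
\end{equation}
Let $\cA',\cB'$ be the families of varieties to which the points of $S'$ are assigned.

\subsection{Each variety keeps many points}
The set $S$ may be a small part of $\cT$. We show that the resulting loss is controlled by the degree at which the varieties are first cut. Put
\[
\alpha=\min\big(\{t\}\cup\{u_i:0\le i\le L,\ a_i<e\}\big),
\]
and define $\beta$ in the same way from the $b_i$.

\begin{lem}\label{keep}
We have $\sigma\lesssim\max(\alpha,\beta)\lesssim\sigma$, and
\begin{equation}\label{sat}
|S'|\gtrsim N|\cA'|(\alpha/t)^{1/(2e)},\qquad|S'|\gtrsim N|\cB'|(\beta/t)^{1/(2e)}.
\end{equation}
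\end{lem}
\begin{proof}
If $\max(\alpha,\beta)<t$, take a generic linear combination of the $F_i$ with $u_i\le\max(\alpha,\beta)$. It vanishes identically on no $e$-dimensional member of $\cA'$ or $\cB'$. Hence $\sigma\lesssim\sigma(S')\lesssim\max(\alpha,\beta)$. If $\max(\alpha,\beta)=t$, this bound is trivial.

To prove $\alpha\lesssim\sigma$, we may assume $\sigma<t$ and $a_0=e$. Let $i\le L$ be the largest index with $a_i=e$, so that $u_{i+1}\ge\alpha$. For $x\in S'$, the component of $Z_i$ through $x$ contains $A_x$. So the polynomial defining $\sigma$ does not vanish on that component. Thus $\Delta_{i+1}(S')\lesssim u_1\cdots u_i\,\sigma$, and stability gives $u_{i+1}\lesssim\sigma$. The same argument applies to $\beta$.

Let $S^+=\{x\in\cT:A_x\in\cA'\}$, so that $|S^+|\ge N|\cA'|$. If $u_i<\alpha$, then $i\le L$ and $a_i=e$. In that case $S^+$ lies in the components of $Z_i$ that meet $S'$, and $\Delta_i(S^+)\lesssim u_1\cdots u_i$. Since $U(S^+)\ge t\ge\alpha$, we get from \eqref{phi} that
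\[
\phi_l(S^+)\gtrsim\prod_{\substack{1\le i\le l\\u_i<\alpha}}\frac t{u_i}\ge\Big(\frac\alpha U\Big)^m\phi_l(S).
\]
The inequality $\Phi(S)\ge\Phi(S^+)$ now gives $|S|\gtrsim|S^+|(\alpha/U)^{(m^2+1)\eps}$. Finally, $\alpha/U\gtrsim(\alpha/t)^{e+1}$ because $\alpha\lesssim\sigma$. This proves the first part of \eqref{sat}, and the second is symmetric.
\end{proof}

\subsection{Comparing Hilbert functions}
Put $\rho_i=u_{i+1}/u_i$ for $0\le i\le L$. We may assume that each $\rho_i$ is either bounded or tends to infinity. By Lemma \ref{structure},
\[
h_{S'}(U)\gtrsim E(U)=\prod_{i=0}^L\rho_i^{m-i}.
\]
By Lemma \ref{bezout} and \eqref{upper}, the points of $S'$ assigned to any one $B$ have Hilbert function $\lesssim\prod_{i=0}^L\rho_i^{b_i}$ in degree $U$. Sum over $B$, and then do the same for $A$. We obtain
\begin{equation}\label{ratio}
\prod_{i=0}^L\rho_i^{m-i-b_i}\lesssim n,\qquad\prod_{i=0}^L\rho_i^{m-i-a_i}\lesssim n.
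\end{equation}

Let $l$ be the first index in $\{0,\dots,L\}$ for which either $a_lb_l=0$, or both $a_l+b_l=m-l$ and $\rho_l\to\infty$. If there is none, put $l=L+1$. Write $u=u_l$, $P_a=\prod_{i<l}\rho_i^{a_i}$ and $P_b=\prod_{i<l}\rho_i^{b_i}$. For each $i<l$, either \eqref{proper} is strict or $\rho_i$ is bounded. So \eqref{ratio} gives
\begin{equation}\label{key}
uP_a\lesssim n,\qquad uP_b\lesssim n.
\end{equation}

If $l=L+1$, then $u=U$, $P_a\ge\alpha^e$ and $P_b\ge\beta^e$. By Lemma \ref{keep}, $n\gtrsim U\sigma^e=t^{e+1}$, contrary to \eqref{params}. Thus $l\le L$.

Suppose that $a_l<e$, and let $j\le l$ be the first index with $a_j<e$. Then $u_j^e\le P_a\le u_ju^{e-1}$. By \eqref{key} we have $u_j^{e+1}\lesssim n$, so $u_j=o(t)$ and $u_j=\alpha$. Therefore
\begin{equation}\label{thin}
P_a\le\alpha u^{e-1}\qquad\text{if }a_l<e.
\end{equation}

If $a_l=0$, then Lemma \ref{bezout} gives $|S'|\lesssim|\cA'|P_a$. By \eqref{key} and \eqref{thin},
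\[
P_a^e=(P_a/u^{e-1})(uP_a)^{e-1}\lesssim\alpha t^{e^2-1},
\]
so $P_a\lesssim t^e(\alpha/t)^{1/e}$. Comparing with \eqref{sat}, we get $N\lesssim t^e$, contrary to \eqref{params}. The case $b_l=0$ is symmetric. We conclude that
\[
a_l,b_l\ge1,\qquad a_l+b_l=m-l,\qquad u_{l+1}/u\to\infty.
\]

\subsection{Choosing a component}
The components $Z$ of $Z_l$ that meet $S'$ partition it into sets $S_Z$. Let $\cA_Z,\cB_Z$ be the varieties to which the points of $S_Z$ are assigned. We will apply Proposition \ref{dense} to one such component, with the $u_i$ enlarged by a constant factor for $i\ge1$. Condition (i) holds. Since $P_a\le u^e$, \eqref{key} gives $P_a\lesssim n^{e/(e+1)}$, and likewise for $P_b$. So (iv) holds.

Suppose that the components failing (ii) contain at least a third of $S'$. Cut each of them by a polynomial that witnesses the failure. We obtain a subset $S''\subset S'$ of density $\gtrsim1$ with
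\[
\Delta_{l+1}(S'')\lesssim u_1\cdots u_l\,u=o(u_1\cdots u_{l+1}).
\]
This contradicts stability.

It remains to treat (iii). If $A\in\cA_Z$, then $\overline A\cap Z_l$ has an $a_l$-dimensional component through a point of $S_Z$ assigned to $A$. Different $Z$ give different components. By Lemma \ref{bezout}, each $A$ belongs to $O(P_a/u^{a_l})$ of the families $\cA_Z$. We claim that
\begin{equation}\label{pieces}
P_a/u^{a_l}\lesssim t^{e-1}(\alpha/t)^{1/(2e)}.
\end{equation}
If $a_l<e$, then $e\ge2$. In this case \eqref{pieces} follows from $a_l\ge1$ and
\[
(P_a/u)^e=(P_a/u^{e-1})^2(uP_a)^{e-2}\lesssim\alpha^2t^{(e+1)(e-2)}=(\alpha/t)^2t^{e(e-1)}.
\]
If $a_l=e$, then the left side of \eqref{pieces} is $1$. For $e\ge2$ the claim follows from $\alpha\ge1$. For $e=1$ it follows because $\alpha=t$. Indeed, if $\alpha<t$, then Lemma \ref{bezout} would give $|S'|\lesssim\alpha|\cA'|$, and \eqref{sat} would give $N\lesssim t$.

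Combining \eqref{pieces}, its analogue for $\cB$, \eqref{sat} and \eqref{params}, we find that
\[
s\sum_Z\big(|\cA_Z|+|\cB_Z|\big)\lesssim\frac{st^{e-1}}N\,|S'|=o(|S'|).
\]
So the components failing (iii) contain $o(|S'|)$ points. Some component therefore satisfies all four conditions. By Proposition \ref{dense}, $(\cA,\cB)$ is not $s$-sparse. This contradiction proves Theorem \ref{main}.\qed

\section{Proofs of Theorem \ref{hyper} and the corollaries}\label{apps}

\begin{proof}[Proof of Theorem \ref{hyper}]
The set $\cT(\mathcal S)$ is finite. Choose coordinates so that none of its hyperplanes is parallel to the $x_d$-axis. As proposed in \cite{ESZ}, lift each hypersurface $\BZ(f)$, with $f$ irreducible, to
\[
\{(x,w)\in k^d\times k^{d-1}:\ f(x)=0,\ \ \partial_df(x)\ne0,\ \ \partial_if(x)+w_i\partial_df(x)=0\text{ for }i<d\}.
\]
The lifts have dimension $d-1$ and bounded complexity. Two lifts meet in a finite set, which records exactly the tangencies of the two hypersurfaces.

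For $2\le r\le n$, let $T_r$ be the number of pairs $(x,H)$ of multiplicity at least $r$. Independently place each lift in $\cA$ with probability $1/r$, in $\cB$ with probability $1/r$, and otherwise in neither. The pair $(\cA,\cB)$ is $s$-sparse. Each point counted by $T_r$ is two-rich with probability at least $1-2(1-1/r)^r>1/4$. The second moment of $|\cA|+|\cB|$ is $O((n/r)^2)$. Apply Theorem \ref{main} with $e=d-1$ and take expectations, to get
\[
T_r\lesssim(n/r)^{2-1/d}+s(n/r)^{2-2/d}.
\]
The sum of the multiplicities is at most $2\sum_{r\ge2}T_r$. Since $2-2/d>1$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{zar}]
Split the family into two parts with at least half of the edges between them. By the K\H{o}v\'ari--S\'os--Tur\'an theorem, the two parts form an $O_s(1)$-sparse pair. For $0\le r\le e$, intersect all the varieties with a generic affine subspace of codimension $r$. This creates no new edges, and each pair that met in dimension $r$ now meets in a finite nonempty set. Every point lies on fewer than $2s$ varieties, so it accounts for $O_s(1)$ pairs. Now apply Theorem \ref{main} for each $r$.
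\end{proof}

\begin{proof}[Proof of Corollary \ref{spheres}]
We use a higher-dimensional form of Lie's correspondence; compare \cite{ZahlSpheres,BES}. Write $d=2e+1$. Represent the sphere with center $z$ and radius $r$ by the two points $(z,\pm r)\in\mathbb C^{2e+2}$. Join two distinct points if the quadratic form $z\cdot z-r^2$ vanishes on their difference. Edges correspond to tangencies, each tangent pair gives an edge, and there is no $K_{2s,2s}$.

Choose coordinates $(v,w)\in\mathbb C^{e+1}\times\mathbb C^{e+1}$ in which the form is $v\cdot w$. After a generic orthogonal transformation, the $2n$ points have distinct $v$-coordinates. For $v\ne0$, the map $T\mapsto Tv$ sends the skew-symmetric matrices onto the $e$-dimensional space $v^\perp$. Let $\mathcal M$ be a generic $e$-dimensional space of skew-symmetric matrices. Then $\mathcal M(v-v')=(v-v')^\perp$ for each of our finitely many pairs of points.

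Associate to $(v,w)$ the $e$-dimensional flat $\{(T,w-Tv):T\in\mathcal M\}$. Two of these flats meet exactly when $(v-v')\cdot(w-w')=0$. Corollary \ref{zar} now gives the exponent $2-1/(e+1)=2-2/(d+1)$.
\end{proof}

\section{Proof of Theorem \ref{jets}}\label{jetproof}
Distinct curves meet with multiplicity at most $D^2$, so we may assume $r<D^2$. Suppose that the sum exceeds $2nN$, where $N=Cn^{1/(r+1)}$ and $C$ is large. Deleting a curve that carries fewer than $N$ of the jets in $\cT_r$ lowers the sum by less than $2N$. After repeated deletions, we are left with a nonempty set of curves, each of which shares its $r$-jet with another at $N$ or more points. Choose coordinates $(x,y)$ so that none of these jets is vertical.

On each curve, $y_j=d^jy/dx^j$ is a rational function of degree $O_D(1)$ for $j\le D^2$. It is regular at smooth points with non-vertical tangent, where it equals $j!$ times the $j$th Taylor coefficient of $y$. Since $p>D^2$, two curves that meet with multiplicity $\mu$ at such a point have the same values of $y_0,\dots,y_{\mu-1}$ and different values of $y_\mu$.

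Lift the curves to $k^{r+2}$ by $(x,y_0,\dots,y_r)$. The lifts are irreducible and have degree $O_D(1)$. Let $I$ be the space of polynomials of degree at most $u$ that vanish on all of them. By \eqref{upper}, $I\ne0$ for some $u=O_D(n^{1/(r+1)})$. Consider the derivations
\[
\mathcal D=\partial_x+\sum_{j\ge0}y_{j+1}\partial_{y_j},\qquad X=\partial_x+\sum_{j=0}^{r-1}y_{j+1}\partial_{y_j}.
\]
Let $G\in I$. For $i\ge1$, the polynomial $\mathcal D^iG$ vanishes along every curve, and it has the form
\[
\mathcal D^iG=y_{r+i}\,\partial_{y_r}G+G_i(x,y_0,\dots,y_{r+i-1}).
\]
Take a point where two curves share an $r$-jet, and let $\mu>r$ be their intersection multiplicity. Evaluate this identity on both curves with $i=\mu-r$, and subtract. We find that $\partial_{y_r}G$ vanishes at the common jet.

So $\partial_{y_r}G$ has at least $N$ zeros on each lift. If $C$ is large, B\'ezout's theorem gives $\partial_{y_r}G\in I$. Then $XG=\mathcal DG-y_{r+1}\partial_{y_r}G$ vanishes on the lifts as well. Since $X$ does not raise degrees, $XG\in I$.

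Thus $I$ is preserved by $\partial_{y_r}$ and by $X$. We have $[\partial_{y_j},X]=\partial_{y_{j-1}}$ for $1\le j\le r$. So $I$ is preserved by every $\partial_{y_j}$, and therefore by $\partial_x$. Let $F$ be a nonzero element of $I$ of least degree. All its partial derivatives are zero. As $F$ is not constant, $p>0$ and $F=G^p$ for some $G$. But then $G$ is a nonzero element of $I$ of smaller degree, a contradiction.\qed

\section{Generalizations and further directions}

\subsection{The range of $n$}
Theorem \ref{hyper} falls short of the range $n\le cp^d$ proposed in \cite{ESZ}. The restriction on $n$ is used only to exclude an inseparable map in Lemma \ref{rulings}. Everywhere else it is enough that $p$ exceed a constant. We do not know whether Theorem \ref{main} holds for all $n\le cp^{e+1}$, which would give the full range.

\subsection{Improved bounds}
For $e=1$ and $s\sim n^{1/2}$, Theorem \ref{main} is attained by $n^{1/2}$ grids of lines in parallel planes. We do not know whether it is sharp for $e\ge2$, and we make no claim that Theorems \ref{hyper} and \ref{jets} are sharp in characteristic zero. For the closely related problem of cutting real circles into pseudo-segments, Chan and Zheng \cite{CZ} have lowered the exponent $3/2$ to $13/9+\eps$. In view of Corollary \ref{spheres}, it is natural to ask whether the exponent in Theorem \ref{hyper} can be lowered to $2-2/(d+1)$ in characteristic zero when $s$ is bounded.

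\begin{thebibliography}{99}\small
\bibitem{BES} S. Bardwell-Evans and A. Sheffer, A reduction for the distinct distances problem in $\mathbb R^d$, \emph{J. Combin. Theory Ser. A} 166 (2019).
\bibitem{CZ} T. M. Chan and D. W. Zheng, Cutting circles and parabolas into fewer pseudosegments, arXiv:2612.08300.
\bibitem{CP} M. Chardin and P. Philippon, R\'egularit\'e et interpolation, \emph{J. Algebraic Geom.} 8 (1999).
\bibitem{CV} C. Crowley and M. Vitturi, A conditional bound on sphere tangencies in all dimensions, arXiv:2301.06414.
\bibitem{ESZ} J. S. Ellenberg, J. Solymosi and J. Zahl, New bounds on curve tangencies and orthogonalities, \emph{Discrete Anal.} 2016:18.
\bibitem{FPSSZ} J. Fox, J. Pach, A. Sheffer, A. Suk and J. Zahl, A semi-algebraic version of Zarankiewicz's problem, \emph{J. Eur. Math. Soc.} 19 (2017).
\bibitem{Fulton} W. Fulton, \emph{Intersection Theory}, 2nd ed., Springer, 1998.
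\bibitem{EGA} A. Grothendieck, \'El\'ements de g\'eom\'etrie alg\'ebrique IV, \emph{Publ. Math. IH\'ES} 24 (1965) and 28 (1966).
\bibitem{GK} L. Guth and N. H. Katz, On the Erd\H{o}s distinct distances problem in the plane, \emph{Ann. of Math.} 181 (2015).
\bibitem{GZ} L. Guth and J. Zahl, Algebraic curves, rich points, and doubly-ruled surfaces, \emph{Amer. J. Math.} 140 (2018).
\bibitem{KT} I. Kalev and A. Ta-Shma, Unbalanced expanders from multiplicity codes, \emph{APPROX/RANDOM} 2022.
\bibitem{Kollar} J. Koll\'ar, Szemer\'edi--Trotter-type theorems in dimension 3, \emph{Adv. Math.} 271 (2015).
\bibitem{MST} A. Milojevi\'c, B. Sudakov and I. Tomon, Point-variety incidences, unit distances and Zarankiewicz's problem for algebraic graphs, arXiv:2403.08756.
\bibitem{OAI} OpenAI, The higher-dimensional Erd\H{o}s distinct-distances conjecture, preprint, 2026, github.com/openai/math.
\bibitem{TYZ} J. Tidor, H.-H. H. Yu and D. Zakharov, The Erd\H{o}s distinct distances problem in $\mathbb R^3$, arXiv:2608.14454.
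\bibitem{W20} M. N. Walsh, The polynomial method over varieties, \emph{Invent. Math.} 222 (2020).
\bibitem{W23} M. N. Walsh, Concentration estimates for algebraic intersections, \emph{Amer. J. Math.} 145 (2023).
\bibitem{ZahlJets} J. Zahl, Counting higher order tangencies for plane curves, arXiv:1807.06580.
\bibitem{ZahlSpheres} J. Zahl, Sphere tangencies, line incidences and Lie's line-sphere correspondence, \emph{Math. Proc. Cambridge Philos. Soc.} 172 (2022).
\end{thebibliography}

\end{document}
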